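\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PR}{\mathbb{P}}
\newcommand{\eps}{\epsilon}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}

\begin{document}

\title[Universality for Achlioptas processes]{On the Erd\H{o}s--R\'enyi universality class of Achlioptas processes and their minimal spanning trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bounded size Achlioptas processes have the same phase transition as the Erd\H{o}s--R\'enyi process, and Addario-Berry and Sen \cite{AS} predicted that their minimal spanning trees have the same scaling limit as that of the complete graph. We prove this prediction, and we remove the assumption of bounded size. We study the size rules that treat all pairs of very large components alike. These include the bounded size rules, the product and sum rules, their reversals, and all mixtures of these. Such a rule is in the Erd\H{o}s--R\'enyi class if and only if, with positive probability, it prefers a pair of very large components to some fixed pair of small ones. In that case we obtain the mean-field behavior of the susceptibility and the giant component, Aldous's limit in the critical window around a random center, and the Gromov--Hausdorff--Prokhorov limit of the minimal spanning tree. In particular, this holds for the reverse product rule, and for the product rule with any positive amount of noise.
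\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}
An Achlioptas process grows a graph on $V_n=\{1,\dots,n\}$ by offering two random edges at each step and adding one of them. Bohman and Frieze \cite{BF} showed that a selection rule can move the phase transition. Since then, a central question has been which rules can change its nature.

We work in continuous time. A \emph{size rule} is a function $F:\mathbb{N}^4\to[0,1]$. Take independent Poisson processes of rate $1/(2n^3)$ indexed by $V_n^4$, and let $G_n(0)$ be the empty graph. Suppose that the process indexed by $(v_1,v_2,v_3,v_4)$ has a point at time $t$, and that $v_i$ lies in a component of $G_n(t-)$ of size $c_i$. Then we add the edge $\{v_1,v_2\}$ with probability $F(c_1,c_2,c_3,c_4)$, and otherwise we add $\{v_3,v_4\}$. The rule $F\equiv1$ gives the Erd\H{o}s--R\'enyi process. A rule has \emph{bounded size} if it does not distinguish between sizes larger than some constant.

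Bounded size rules are now well understood. Spencer and Wormald \cite{SW} located their critical time, and Janson and Spencer \cite{JS} showed that the Bohman--Frieze giant grows linearly. Bhamidi, Budhiraja and Wang \cite{BBW1,BBW2} identified the critical window, and Sen \cite{Sen} bounded the largest subcritical component. Riordan and Warnke \cite{RW3} then proved that all these rules share the main features of the Erd\H{o}s--R\'enyi transition.

Much less is known for unbounded rules. The product rule, which selects the edge with the smaller product of component sizes, was introduced into physics as a model of explosive percolation \cite{ADS}. Riordan and Warnke showed that every Achlioptas process has a continuous transition \cite{RW1}, and that every size rule has a deterministic limit until its susceptibility diverges \cite{RW2}. For some unbounded rules, such as the reverse product rule, they also showed in \cite{RW2} that the giant appears at that time. We know of no earlier result that places such a rule in the Erd\H{o}s--R\'enyi class.

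A finer test of universality is the minimal spanning tree (MST). Give each edge its arrival time as a weight. By Kruskal's algorithm, the minimal spanning forest then consists of the edges that joined two distinct components when they arrived. Addario-Berry, Broutin, Goldschmidt and Miermont \cite{ABGM} proved that the MST of the complete graph, scaled by $n^{-1/3}$, converges to a random compact tree $\cM$ of Minkowski dimension $3$. Addario-Berry and Sen \cite{AS} obtained the same limit for random $3$-regular graphs, and listed bounded size rules among the models for which it should hold; see also the open problems in \cite{BBW1}. For MSTs of inhomogeneous random graphs, see \cite{BS,Saf}.

In this paper we decide, for a large class of bounded and unbounded rules, which ones have the Erd\H{o}s--R\'enyi transition (Theorem \ref{thm:class}). We show that the MST of each of these converges to a multiple of $\cM$ (Theorem \ref{thm:mst}). The second result is new even for the Bohman--Frieze process.

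Several of our tools have precedents. Treating subcritical components as the vertices of an inhomogeneous random graph goes back to \cite{SW,JS,BBW2}. Tracking distances along with susceptibilities is an idea of \cite{BBSW}, whose first version also treats the critical components of bounded size rules as metric spaces. The geometric sequence of supercritical times comes from \cite{ABR}, and the comparison through a $3$-regular kernel from \cite{AS}. Two points are specific to this paper. First, a bound on the moment of order $3/2$ shows that the decisions of an unbounded rule become nearly irrelevant to large components, at a polynomial rate. Second, we compare trees at a polynomial distance above the critical window, so the tree inside the window never has to be analyzed.

Section \ref{sec:results} states the results. Section \ref{sec:transition} treats the phase transition, and Section \ref{sec:tree} treats the spanning tree and gives examples.

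\section{Main Results}\label{sec:results}
Let $f(i,j;k,l)$ be the probability that the rule selects an edge whose ends lie in components of sizes $i,j$ over an edge with sizes $k,l$, when the two edges and their ends are presented in uniformly random order. Thus $f(i,j;k,l)+f(k,l;i,j)=1$. We call the rule \emph{stable} if there are a constant $A\geq1$ and a function $f_\infty$ such that
\[
f(i,j;k,l)=f_\infty(k,l)\quad\text{whenever }\min(i,j)\geq A\max(k,l).
\]
A stable rule is \emph{permissive} if $f_\infty$ is not identically zero.

Write $L_i(t)$ for the size of the $i$th largest component of $G_n(t)$, and $x_k(t)$ for the proportion of vertices in components of size $k$. If $u,v$ lie in the same component, let $|P_{uv}|$ be the number of vertices on the path between them in the minimal spanning forest. Put
\[
S_p(t)=\frac1n\sum_{C}|C|^p,\qquad D_p(t)=\frac1n\sum_C\sum_{u,v\in C}|P_{uv}|^p,
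\]
where $C$ runs over the components. We abbreviate ``with probability tending to one'' to whp.

We use \cite[Theorem 1 and the discussion after it]{RW2}, which also covers randomized rules. In our time scale, it gives for every size rule a time $t_c\in(0,\infty)$ and functions $\rho_k$ with the following properties.
\begin{itemize}
\item[(R1)] $x_k\to\rho_k$ in probability, uniformly on $[0,t_c]$, and $\sum_k\rho_k(t)=1$ for $t\leq t_c$.
\item[(R2)] For $t<t_c$ there are $a,C>0$ such that whp $\sum_{k\geq m}x_k(t)\leq Ce^{-am}$ for all $m$. Hence $S_p(t)$ converges in probability to $s_p(t):=\sum_kk^{p-1}\rho_k(t)$.
\item[(R3)] $s_2(t)\to\infty$ as $t\uparrow t_c$.
\end{itemize}
For a stable rule, set $b=2\sum_{k,l}f_\infty(k,l)\rho_k(t_c)\rho_l(t_c)$. Let $(\xi_i(\lambda))_{i\geq1}$ be Aldous's limit \cite{Aldous} for the rescaled component sizes of $G(n,n^{-1}+\lambda n^{-4/3})$.

\begin{theorem}\label{thm:class}
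Let $F$ be a stable size rule.

\noindent{\upshape(a)} If $F$ is not permissive, then $(t_c-t)s_2(t)\to\infty$ as $t\uparrow t_c$.

\noindent{\upshape(b)} If $F$ is permissive, then $b>0$, and there is a constant $\beta>0$ for which the following hold.
\begin{itemize}
\item[(i)] As $t\uparrow t_c$, we have $b(t_c-t)s_2(t)\to1$ and $s_3(t)/s_2(t)^3\to\beta$.
\item[(ii)] For every $\eta>0$ and every sufficiently small fixed $\eps>0$, whp
\[
\left|\frac{L_1(t_c+\eps)}{\eps n}-\frac{2b}{\beta}\right|\leq\eta.
\]
\item[(iii)] There are stopping times $\hat t=\hat t_n$, converging to $t_c$ in probability, such that for every $\lambda\in\mathbb{R}$, in the product topology,
\[
\left(\frac{\beta^{1/3}}{n^{2/3}}\,L_i\Big(\hat t+\frac{\lambda\beta^{2/3}}{b\,n^{1/3}}\Big)\right)_{i\geq1}\stackrel{d}{\longrightarrow}\big(\xi_i(\lambda)\big)_{i\geq1}.
\]
\end{itemize}
\end{theorem}

Let $M_n(t)$ be the MST of the largest component of $G_n(t)$, with the tree distance and the uniform probability measure on its vertices. Every size rule eventually connects the graph, and $M_n(\infty)$ denotes the final tree. For a metric measure space $X$, we write $aX$ for $X$ with all distances multiplied by $a$. By \cite{ABGM}, when $F\equiv1$,
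\begin{equation}\label{eqn:ABGM}
n^{-1/3}M_n(\infty)\stackrel{d}{\longrightarrow}\cM
\end{equation}
in the Gromov--Hausdorff--Prokhorov (GHP) topology.

\begin{theorem}\label{thm:mst}
Let $F$ be stable and permissive. For $t<t_c$, $D_1(t)$ converges in probability to a constant $d_1(t)$, and
$c_F:=\lim_{t\uparrow t_c}d_1(t)/s_3(t)^{2/3}$
exists in $(0,\infty)$. For every fixed $t\in(t_c,\infty)$,
\[
n^{-1/3}M_n(t)\stackrel{d}{\longrightarrow}c_F\,\cM
\]
in the GHP topology. The same holds for $t=\infty$ if, for some $K$,
\begin{equation}\label{eqn:late}
\inf\{f(i,j;k,l):\ i,j,k,l>K\}>0.
\end{equation}
\end{theorem}

Bounded size rules satisfy all these hypotheses (Section \ref{sec:examples}), so the prediction of \cite{AS} follows.

\begin{corollary}\label{cor:bsr}
For every bounded size rule, $n^{-1/3}M_n(\infty)$ converges in distribution to $c_F\cM$ in the GHP topology. In particular, the diameter of the tree divided by $n^{1/3}$ has a strictly positive distributional limit.
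\end{corollary}

\begin{remark}
For bounded size rules, Theorem \ref{thm:class}(b) is known, with $\hat t=t_c$ \cite{BBW2,RW3}. For unbounded rules we do not prove that $\hat t$ can be replaced by $t_c$, nor that $L_1(t)/n$ converges for fixed $t>t_c$. For rules that are not permissive, we prove nothing beyond part (a).
\end{remark}

\section{Proofs for the phase transition}\label{sec:transition}
From now on the rule is stable, and $C,c$ denote positive constants that may change from line to line. We write
\[
\Lambda=n^{0.001},\qquad\chi=S_2,\qquad R=\max_{u,v}|P_{uv}|,
\]
and $\cL X$ for the drift of a jump process $X$.

\subsection{Connection between size rules and an inhomogeneous random graph model}\label{sec:connection}
A given pair $u\neq v$ is offered at rate $2/n$, against a uniformly random competitor. So if $u$ and $v$ lie in components of sizes $i$ and $j$, possibly the same component, they are joined at rate $b_t(i,j)/n$, where
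\[
b_t(i,j)=2\sum_{k,l}f(i,j;k,l)x_k(t)x_l(t)\in[0,2].
\]
We construct the process from a Poisson process of \emph{proposals} $(\{u,v\},t,U)$ with $U>0$. Its intensity is $dt\,dU/n$ for each pair, and half of that for each loop. A proposal is accepted if $U\leq b_{t-}(i,j)$. Let $\cF_t$ be generated by the proposals up to time $t$.

Put $b_t=2\sum_{k,l}f_\infty(k,l)x_k(t)x_l(t)$ and $T_t(m)=\sum_{k>m}x_k(t)$. If $N$ edges are added between times $s$ and $t$, then $\sum_{k\leq m}|x_k(t)-x_k(s)|\leq4mN/n$. Stability therefore gives
\begin{equation}\label{eqn:rate}
|b_t(i,j)-b_s|\leq8T_s(m)+32mN/n\quad\text{for }i,j\geq Am.
\end{equation}
Take $s=t_c$ and use (R1). For every $\eta>0$ we get $K,\delta>0$ such that whp
\begin{equation}\label{eqn:flat}
|b_t(i,j)-b|\leq\eta\quad\text{for all }i,j>K\text{ and }|t-t_c|\leq\delta.
\end{equation}

Since $f(i,j;i,j)=1/2$, we have $\cL x_k\geq x_1^2x_{k-1}^2-2kx_k-O(1/n)$ for $k\geq2$. Also $\cL x_1\geq-2x_1$, and the jumps of $x_k$ are $O(1/n)$. By induction on $k$,
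\begin{equation}\label{eqn:positive}
\text{on each compact subset of }(0,\infty),\text{ whp }x_k\text{ is at least a positive constant.}
\end{equation}
Hence $b>0$ exactly when the rule is permissive. Except in the proof of Theorem \ref{thm:class}(a), we assume that it is.

Given weights $w_B\geq0$ on a finite set, let $H(w)$ be the multigraph with a Poisson$(w_Bw_{B'})$ number of edges between $B\neq B'$ and a Poisson$(w_B^2/2)$ number of loops at $B$, all independent. Write $\sigma_p(w)=\sum_Bw_B^p$.

Let $s$ be a stopping time. Call the components of $G_n(s)$ \emph{blobs}, and evaluate $\chi$ and $S_p$ at time $s$. Let $\bar b\geq b/2$, $K\leq\chi$ and $\eta\leq1/2$ be $\cF_s$-measurable. Define
\[
h_B^\pm=\sqrt{1\pm\eta}\quad\text{if }|B|>K,\qquad h_B^-=0,\ \ h_B^+=4/b\quad\text{if }|B|\leq K.
\]
For $\nu\in(0,2]$, let $G^\pm(\nu)$ consist of the blobs and of those proposals in the time interval $(s,s+\nu/(\bar b\chi)]$ that have $U\leq\bar b\,h_B^\pm h_{B'}^\pm$, where $B,B'$ contain the two ends. Given $\cF_s$, the graph that $G^\pm(\nu)$ induces on the blobs is $H(w^\pm(\nu))$, where
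\[
w^\pm_B(\nu)=h_B^\pm|B|\sqrt{\nu/(n\chi)}.
\]
Its edges have independent uniform ends within the blobs, and independent uniform arrival times. Since $S_p\geq\chi^{p-1}$,
\begin{equation}\label{eqn:sigma}
\sigma_p(w^\pm(\nu))=\big(1+O(\eta+K/\chi)\big)\,nS_p\Big(\frac{\nu}{n\chi}\Big)^{p/2},\qquad p=2,3,4.
\end{equation}
On the event that $|b_t(i,j)-\bar b|\leq\eta\bar b$ for all $i,j>K$ and $s\leq t\leq s+2/(\bar b\chi)$, we have
\begin{equation}\label{eqn:sandwich}
G^-(\nu)\subset G_n\big(s+\nu/(\bar b\chi)\big)\subset G^+(\nu).
\end{equation}

Two lemmas make this comparison useful. The first describes the blobs. Let
\[
\tau=\inf\{t:\chi(t)\geq n^{0.33}\},\qquad\hat t=\tau+\frac{1}{b_\tau\chi(\tau)}.
\]

\begin{lemma}\label{lem:sub}
We have $\tau\to t_c$ and $b_\tau\to b$ in probability. For $t<t_c$, $D_1(t)$ converges in probability to a constant $d_1(t)$. Moreover:

\noindent{\upshape(i)} For every $\zeta>0$, whp $L_1\leq\chi^2n^\zeta$ and $R\leq\chi n^\zeta$ at all times $t\leq\tau$.

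\noindent{\upshape(ii)} The suprema of $S_{3/2}/\chi^{5/12}$ and $S_4/\chi^5$ over $[0,\tau]$ are tight.

\noindent{\upshape(iii)} There are constants $\alpha,\beta>0$ with the following property. For every $\eta>0$ there is $t_1<t_c$ such that, with probability at least $1-\eta$ for large $n$, the quantities
\[
D_1(t)/(\alpha\chi(t)^2),\qquad S_3(t)/(\beta\chi(t)^3),\qquad b\chi(t)(\hat t-t)
\]
are within $\eta$ of $1$ for all $t\in[t_1,\tau]$.
\end{lemma}

The second describes a slightly supercritical $H(w)$. When $w\leq w'$, we obtain $H(w')$ from $H(w)$ by adding independent edges. The weight of a set of blobs is the sum of their weights.

\begin{lemma}\label{lem:irg}
There is an absolute constant $\gamma_0>0$ such that the following holds for each fixed $c>0$. Let $w\leq w'$ be weights on at most $n$ blobs, and put $\sigma_p=\sigma_p(w)$ and $W=\max w'_B$. Suppose that
\[
\theta:=\sigma_2-1>0,\qquad\gamma:=\theta\sigma_4/\sigma_3^2\leq\gamma_0,\qquad\sigma_2(w')\leq1+5\theta/4,\qquad W^2\leq\theta^3n^{-c}.
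\]
Then, with probability $1-n^{-\omega(1)}$, $H(w)$ has a component $\cC$ of $w$-weight $(2+O(\gamma)+o(1))\theta/\sigma_3$, and every component of $H(w')\setminus\cC$ has $w'$-weight at most $W\theta^{-2}\log^3n$ and contains no path with more than $\theta^{-1}\log^2n$ edges.
\end{lemma}

These are proved in Sections \ref{sec:sub} and \ref{sec:irg}. We use \eqref{eqn:sandwich} in two regimes, and it holds whp in both.
\begin{itemize}
\item[(I)] $s=\tau$, $\bar b=b_\tau$, $K=A\chi^{0.9}$ and $\eta=\chi^{-0.03}$. Here we apply \eqref{eqn:rate} with $m=\chi^{0.9}$, using $T_\tau(m)\leq S_{3/2}m^{-1/2}=O_P(\chi^{-1/30})$ and $N=O_P(n/\chi)$. The relative error in \eqref{eqn:sigma} is $O(\Lambda^{-9})$.
\item[(II)] $\bar b=b$, the number $\eta$ is a small constant, $K$ is given by \eqref{eqn:flat} with $\eta b$ in place of $\eta$, and $s\leq\tau$ is such that $\chi(s)$ exceeds a sufficiently large constant.
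\end{itemize}

\subsection{Proof of Theorem \ref{thm:class}}
(a) Here $b=0$, so \eqref{eqn:flat} gives $\cL\chi\leq\eta\chi^2+4K\chi$ on $[t_c-\delta,t_c)$. By (R2), the martingale part of $\chi$ tends to zero on compact subintervals. Hence $s_2'\leq\eta s_2^2+4Ks_2$. With (R3) this yields $1/s_2(t)\leq2\eta(t_c-t)$ near $t_c$, and $\eta$ is arbitrary.

(b) Part (i) is Lemma \ref{lem:sub}(iii) at fixed times.

For (ii), fix a small $\theta>0$ and use regime (II) with $\eta=\theta^2$ and $s=t_c-\eps/\theta$, where $\eps$ is small in terms of $\theta$. Then $t_c+\eps=s+\nu/(b\chi)$, and whp $\nu=1+\theta+O(\theta^2)$. By Lemma \ref{lem:sub}, $s_4s_2/s_3^2$ is bounded near $t_c$. So Lemma \ref{lem:irg} applies with $w=w'=w^-(\nu)$ and with $w=w'=w^+(\nu)$, and $\gamma=O(\theta)$ in both cases. The first application bounds $L_1(t_c+\eps)$ from below and the second from above. Both bounds equal
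\[
(2+O(\theta))\,\theta n\chi^2/S_3=(2+O(\theta))\,b\eps n/\beta .
\]

For (iii), we use Proposition 4 of \cite{Aldous}. It concerns a graph in which vertices of masses $z_B,z_{B'}$ are joined with probability $1-\exp(-qz_Bz_{B'})$. It states that the ordered component masses converge to $(\xi_i(\lambda))$ if
\[
\sigma_3(z)/\sigma_2(z)^3\to1,\qquad q-1/\sigma_2(z)\to\lambda,\qquad\max z_B/\sigma_2(z)\to0.
\]
In regime (I), the time in the statement corresponds to $\nu=1+\lambda\beta^{2/3}b_\tau\chi/(bn^{1/3})$. The graphs $G^\pm(\nu)$ have the required form with
\[
z_B^\pm=\beta^{1/3}n^{-2/3}h_B^\pm|B|,\qquad q=\nu n^{1/3}/(\beta^{2/3}\chi).
\]
The three conditions hold in probability by Lemma \ref{lem:sub} and \eqref{eqn:sigma}, because $\Lambda^{-9}n^{1/3}/\chi\to0$. For each $r$, the rescaled sum of the $r$ largest component sizes of $G_n$ lies between the corresponding sums for $G^-$ and $G^+$. The two bounds have the same limit law, so their difference tends to zero in probability. This proves (iii). \qed

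\subsection{Proof of Lemma \ref{lem:sub}}\label{sec:sub}
Let $\tau'$ be the minimum of $\tau$ and the first time at which one of the inequalities
\begin{equation}\label{eqn:stop}
L_1\leq\chi^2\Lambda,\qquad R\leq\chi\Lambda,\qquad S_3\geq\chi^3/\Lambda,\qquad D_1\geq\chi^2/\Lambda
\end{equation}
fails. By (R2), whp $\tau'>t_1$ for every fixed $t_1<t_c$.

\emph{Step 1: the martingales are negligible.} Before $\tau'$ we have $\chi^3\leq n\Lambda^{-10}$ and $S_4\geq S_3^2/\chi$. The jumps of $\chi,S_3,S_4,D_1$ are at most $2L_1^2/n$, $6L_1^3/n$, $14L_1^4/n$ and $4L_1^2R/n$. So if $X$ is one of these four processes, each jump up to and including $\tau'$ satisfies $\Delta X/X_-\leq\Lambda^{-3}$.

Since $X$ is increasing and polynomially bounded, $\sum\Delta X/X_-=O(\log n)$, and hence $\sum(\Delta X/X_-)^2=o(1)$. This controls both the error in replacing $\sum\Delta X/X_-$ by the increment of $\log X$, and the quadratic variation of its martingale part. Thus, uniformly for $t_1\leq t\leq\tau'$,
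\begin{equation}\label{eqn:log}
\log\frac{X(t)}{X(t_1)}=\int_{t_1}^t\frac{\cL X}{X}+o_P(1).
\end{equation}

\emph{Step 2: rough growth rates.} Let $X$ be $\chi$, $D_1$ or $S_3$, and put $a=1,2$ or $3$ respectively. Write $X=n^{-1}\sum_CX(C)$. An edge $xy$ joining $C$ to $C'$ creates paths with $|P_{uv}|=|P_{ux}|+|P_{yv}|$. In all three cases we find
\begin{equation}\label{eqn:drift}
\cL X=\frac{a}{n^2}\sum_{C\neq C'}b_t(|C|,|C'|)\,X(C)\,|C'|^2,
\end{equation}
where the sum is over ordered pairs. The missing terms $C=C'$ amount to $O(XL_1^2/n)=O(\Lambda^{-8}\chi X)$.

Fix a small $\eta$, and take $K,\delta$ from \eqref{eqn:flat}. The terms of \eqref{eqn:drift} with $\min(|C|,|C'|)\leq K$ contribute $O(K^2X)$. Choose $t_1$ so close to $t_c$ that $s_2(t_1)$ is large in terms of $K,\delta,\eta$. Then whp
\begin{equation}\label{eqn:rough}
\cL X/X=(ab+O(\eta))\chi\quad\text{for }t_1\leq t<\min(\tau',t_c+\delta).
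\end{equation}
Put $\tilde\chi(t)=\chi(t_1)\exp\int_{t_1}^t\cL\chi/\chi$. By \eqref{eqn:log} and \eqref{eqn:rough}, whp and uniformly in this range,
\begin{equation}\label{eqn:tilde}
\tilde\chi/\chi=1+o(1),\qquad(1/\tilde\chi)'=-b+O(\eta).
\end{equation}
So $\tau'\leq t_1+2/(b\chi(t_1))<t_c+\delta$. It follows that $\tau'\to t_c$ and $b_{\tau'}\to b$ in probability. For $0<\zeta<1$, we also get
\begin{equation}\label{eqn:integral}
\int_t^{\tau'}\chi^{1-\zeta}\leq C\zeta^{-1}\chi(t)^{-\zeta},\qquad t_1\leq t\leq\tau'.
\end{equation}

Write $Y\prec\chi^\gamma$ if $\sup_{t\leq\tau'}Y\chi^{-\gamma-\zeta}$ is tight for every $\zeta>0$. Times before $t_1$ cause no difficulty, by (R2). Since $\eta$ is arbitrary, \eqref{eqn:log} and \eqref{eqn:rough} give
\begin{equation}\label{eqn:lower}
1/D_1\prec\chi^{-2},\qquad1/S_3\prec\chi^{-3}.
\end{equation}

\emph{Step 3: upper bounds.} We use the following criterion. Let $\gamma>0$, and let $X\geq0$ be increasing and tight at each fixed time before $t_c$. Suppose that for every $\eta>0$ there are $t_1<t_c$ and $Y\prec\chi^{\gamma+1}$ such that whp
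\[
\cL X\leq(\gamma b+\eta)\chi X+Y\quad\text{on }[t_1,\tau').
\]
Then $X\prec\chi^\gamma$. Indeed, given $\zeta$, take $\eta$ small enough that the drift of $X\tilde\chi^{-\gamma-\zeta}$ is at most $Y\tilde\chi^{-\gamma-\zeta}$. The time integral of this bound is tight by \eqref{eqn:integral}. Stop when the integral exceeds a large constant, and apply the maximal inequality for nonnegative supermartingales.

For integer $p$, the binomial theorem and the argument for \eqref{eqn:rough} give
\begin{align*}
\cL S_p&\leq(pb+\eta)\chi S_p+C\sum_{q=2}^{p-2}S_{q+1}S_{p-q+1},&&p\geq3,\\
\cL D_p&\leq(2b+\eta)\chi D_p+C\sum_{q=1}^{p-1}D_qD_{p-q},&&p\geq1.
\end{align*}
By induction on $p$, we obtain $S_p\prec\chi^{2p-3}$ and $D_p\prec\chi^{p+1}$. Now $L_1\leq(nS_p)^{1/p}$ and $R\leq(nD_p)^{1/p}$ for every $p$, so (i) holds up to and including $\tau'$. Together with \eqref{eqn:lower}, this shows that \eqref{eqn:stop} still holds at $\tau'$. Hence whp $\tau'=\tau$.

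Next we claim that
\begin{equation}\label{eqn:threehalves}
(x+y)^{3/2}-x^{3/2}-y^{3/2}\leq(\sqrt2-1)\big(x\sqrt y+y\sqrt x\big)\qquad(x,y\geq0).
\end{equation}
To see this, normalize $x+y=1$ and put $z=\sqrt{xy}\in[0,1/2]$. The claim becomes $(1+2z)^{-1/2}\leq1-(2-\sqrt2)z$, which says that a convex function lies below its chord. From \eqref{eqn:threehalves} we get
\[
\cL S_{3/2}\leq\big((\sqrt2-1)b+\eta\big)\chi S_{3/2}+C\sqrt K\,\chi .
\]
Thus $S_{3/2}\prec\chi^{\sqrt2-1}$. Since $\sqrt2-1<5/12$, the first half of (ii) follows.

\emph{Step 4: sharp growth rates.} By \eqref{eqn:rate} with $s=t$,
\[
|b_t(i,j)-b_t|\leq8T_t(i/A)+8T_t(j/A).
\]
Markov's inequality gives
\[
\Xi:=\frac1n\sum_C|C|^2\,T_t(|C|/A)\leq\sqrt A\,S_{3/2}^2\prec\chi^{5/6}.
\]
Let $X'$ be $\chi$, $D_2$ or $S_4$ according as $X$ is $\chi$, $D_1$ or $S_3$, so that $X'\prec\chi^{2a-1}$. By the Cauchy--Schwarz inequality,
\[
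\frac1n\sum_CX(C)\,T_t(|C|/A)\leq(X'\Xi)^{1/2}\prec\chi^{a-1/12}.
\]
Insert these bounds in \eqref{eqn:drift} and use \eqref{eqn:lower}. We obtain
\[
|\cL X/X-ab_t\chi|\leq Z_n\chi^{1-1/50}\quad\text{for }t<\tau,
\]
with $Z_n$ tight. The main terms cancel in $\log(X/\chi^a)$. By \eqref{eqn:log} and \eqref{eqn:integral}, whp the oscillation of $\log(X/\chi^a)$ on $[t_1,\tau]$ is therefore at most
\begin{equation}\label{eqn:osc}
CZ_n\,s_2(t_1)^{-1/50}+o_P(1).
\end{equation}

At a fixed time $t<t_c$, the variables $\chi$ and $S_3$ have deterministic limits. So does $D_1$. Indeed, let $y_k$ be the contribution to $D_1$ of the components of size $k$. It has jumps $O(1/n)$, and
\[
\cL y_k=\sum_{i+j=k}(i+2j)\,b_t(i,j)\,y_ix_j-ky_k\sum_jb_t(k,j)\,x_j+O(1/n).
\]
This is a triangular linear system whose coefficients converge by (R1). So each $y_k$ converges. The tail is controlled by $y_k\leq k^2x_k$ and (R2).

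Now \eqref{eqn:osc} shows that $\log(d_1/s_2^2)$ and $\log(s_3/s_2^3)$ are Cauchy as $t\uparrow t_c$. Call their limits $\log\alpha$ and $\log\beta$. The first two assertions of (iii) follow from \eqref{eqn:osc}, and the third follows by integrating \eqref{eqn:tilde}.

Finally, $\cL S_4\leq(4b+\eta)\chi S_4+6S_3^2$. So, up to the error in \eqref{eqn:log}, $\log(S_4/\chi^5)$ decreases whenever $S_4/\chi^5>C(S_3/\chi^3)^2$. This proves the second half of (ii). \qed

\subsection{Proof of Lemma \ref{lem:irg}}\label{sec:irg}
We use the exploration of Aldous and Limic \cite{AL}. Give the blobs independent exponential variables $\xi_B$ of rates $w_B$. Start a queue with a root $B_0$. When $B$ is served, allot to it the next interval of length $w_B$ on $[0,\infty)$, and add to the queue all undiscovered $B'$ whose $\xi_{B'}$ falls in that interval. This explores the component of $B_0$ in $H(w)$. The weight $y^*$ of the component is the first $y$ at which the discovered weight equals $y$. At any $y\leq y^*$, the discovered weight lies between $V(y)$ and $V(y)+W$, where
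\[
V(y)=\sum_Bw_B\mathbf{1}\{\xi_B\leq y\}.
\]

Put $y_0=W\theta^{-2}\log^3n$ and $y_1=3\theta/(2\sigma_3)$. The bound $\sigma_3^2\leq\sigma_2\sigma_4$ shows that $\theta$ is small when $\gamma_0$ is. Since $\sigma_3\leq2W$, we have $y_0=o(y_1)$. A Taylor expansion gives
\[
\E V(y)=(1+\theta)y-\sigma_3y^2/2+O(\sigma_4y^3).
\]
Apply Chernoff's bound, with relative deviation $\theta/\sqrt{\log n}$, on a fine grid of values of $y$. With probability $1-n^{-\omega(1)}$,
\begin{equation}\label{eqn:walk}
V(y)=y\big(1+\theta-\sigma_3y/2+O(\gamma\theta)+o(\theta)\big)\quad\text{for all }y\in[y_0,2y_1].
\end{equation}
So either $y^*\leq y_0$, or $y^*=(2+O(\gamma)+o(1))\theta/\sigma_3>y_1$.

In the second case, stop the exploration at $y_1$, and let $\mathcal{U}$ be the set of undiscovered blobs. No edge of $H(w')$ inside $\mathcal{U}$ has been exposed. The sum $\sum_Bw_B^2\mathbf{1}\{\xi_B\leq y_1\}$ has mean at least $3\theta/2-O(\gamma\theta)$, and its terms are at most $W^2$. So it exceeds $11\theta/8$ with probability $1-n^{-\omega(1)}$. In that event,
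\[
\sum_{B\in\mathcal{U}}(w'_B)^2\leq1-\theta/8.
\]

The expected number of paths with $r$ edges in $\mathcal{U}$ is then at most $2n(1-\theta/8)^{r-1}$. This gives the bound on paths. Now explore a component of $H(w')$ inside $\mathcal{U}$ in the same way. Its weight can exceed $y_0$ only if the analogue of $V(y_0)$ is at least $y_0-W$, while its mean is at most $(1-\theta/8)y_0$. This has probability $n^{-\omega(1)}$.

A union bound over $B_0$ shows that every component of $H(w)$ of weight greater than $y_0$ has the properties claimed for $\cC$. To see that one exists, continue the exploration from a new root whenever the queue empties. The discovered weight is still at least $V(y)$, so by \eqref{eqn:walk} the queue does not empty during $[y_0,y_1]$. \qed

\section{Proofs for the minimal spanning tree}\label{sec:tree}
Fix $t>t_c$ as in Theorem \ref{thm:mst}, and write $M=M_n(t)$. Put
\[
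\theta_0=\Lambda^{-3},\qquad t_0=\tau+\frac{1+\theta_0}{b_\tau\chi(\tau)},
\]
and let $\cG_0$ be the largest component of $G_n(t_0)$.

We compare $M$ with a tree that does not depend on the rule. For even $k$, let $\Gamma_k$ be the $3$-regular configuration model on $k$ vertices. Give its $3k/2$ edges Dirichlet$(1,\dots,1)$ lengths. Let $Z_1,Z_2,\dots$ be independent uniform points of $\Gamma_k$. For $i=1,2,\dots$ in turn, cut the graph at $Z_i$ if this point lies on a cycle of what is left. It is classical that $\Gamma_k$ is connected whp, and the result is then a tree. Multiply its distances by $2(3k/4)^{2/3}$, equip it with the normalized length measure, and call it $\cK_k$. If $\Gamma_k$ is disconnected, let $\cK_k$ be a point.

\subsection{Proof of Theorem \ref{thm:mst}}
We need three lemmas. The first says that the shape of $M$ is already decided at time $t_0$.

\begin{lemma}\label{lem:after}
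Whp $\cG_0$ spans a subtree of $M$, and every vertex of $M$ is within distance $o(n^{1/3})$ of it. Let $\pi:M\to\cG_0$ be the nearest point map, and let $u,v$ be independent uniform vertices of $M$. Jointly with $\cF_{t_0}$, the pair $(\pi u,\pi v)$ is within total variation distance $o(1)$ of a pair of independent uniform vertices of $\cG_0$.
\end{lemma}

The second identifies that shape.

\begin{lemma}\label{lem:core}
From $\cF_{t_0}$ and independent randomness, one can construct random numbers $k_n$ and $a_n$, a tree $\cK$ and a map $\Phi:\cG_0\to\cK$ with the following properties.

\noindent{\upshape(i)} In probability, $k_n/\Lambda\to4/(3\beta^2)$ and $a_n\to\alpha\beta^{-2/3}$. Given $k_n$, the tree $\cK$ has the law of $\cK_{k_n}$.

\noindent{\upshape(ii)} As a map from $n^{-1/3}M_n(t_0)$ to $a_n\cK$, $\Phi$ has distortion $o_P(1)$ and an $o_P(1)$-dense image.

\noindent{\upshape(iii)} If $u,v$ are independent uniform vertices of $\cG_0$, then $(\cK,\Phi u,\Phi v)$ is within total variation distance $o(1)$ of $\cK$ with two independent points drawn from its length measure.
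\end{lemma}

The third removes the randomness of $k_n$. A step with the same purpose is central in \cite{AS}.

\begin{lemma}\label{lem:cont}
If $k\to\infty$ and $k\leq k'=(1+o(1))k$, there is a coupling in which $d_{\mathrm{GHP}}(\cK_{k'},a\cK_k)\to0$ in probability, for some random $a$ that tends to $1$ in probability.
\end{lemma}

By Lemma \ref{lem:sub}, $c_F$ exists and equals $\alpha\beta^{-2/3}$. By Lemmas \ref{lem:after} and \ref{lem:core}, the map $\Psi=\Phi\circ\pi$ from $n^{-1/3}M$ to $a_n\cK$ has distortion $o_P(1)$ and an $o_P(1)$-dense image.

Let $\mu$ be the image under $\Psi$ of the uniform measure on $M$, and let $\mu_0$ be the length measure on $\cK$. For any set $S\subset\cK$ determined by $\cK$, we have $\E(\mu(S)-\mu_0(S))^2\to0$. This follows by expanding the square and using the statements about two sampled points in the two lemmas.

Suppose that the trees $\cK$ are tight in the Gromov--Hausdorff topology. With probability close to one, $\cK$ can then be partitioned into a bounded number of sets of small diameter. So the Prokhorov distance between $\mu$ and $\mu_0$ tends to zero in probability, and therefore
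\begin{equation}\label{eqn:close}
d_{\mathrm{GHP}}(n^{-1/3}M,a_n\cK)\to0\quad\text{in probability}.
\end{equation}

Apply this first to $F\equiv1$ and $t=\infty$. Here $b_t(i,j)=1$, so \eqref{eqn:drift} gives $\alpha=\beta=1$. Tightness follows from \eqref{eqn:ABGM} and the properties of $\Psi$. Then \eqref{eqn:ABGM} and \eqref{eqn:close} show that $\cK_{k_n}\to\cM$ in distribution. Given a large even $k$, choose $n$ so that $4\Lambda/3\sim k$. Lemma \ref{lem:cont} now yields
\[
\cK_k\stackrel{d}{\longrightarrow}\cM\quad\text{as }k\to\infty.
\]
For a general rule, this gives both the tightness needed for \eqref{eqn:close} and the limit $a_n\cK\to c_F\cM$. \qed

\subsection{Proof of Lemma \ref{lem:after}}
\emph{Step 1: a sequence of times.} Fix $\kappa>0$. We allow an exceptional event of probability $O(\kappa)$. This suffices, because the conclusions do not involve $\kappa$. By Lemma \ref{lem:sub}, there is a small constant $\theta$ such that $\theta S_4\chi/S_3^2\leq\gamma_0/2$ on $[0,\tau]$, except with probability $\kappa$. Then choose $\eta\leq\kappa$ much smaller than $\theta$, and finally a large constant $\chi^*$.

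Define pairs $(s_j,\theta_j)$ for $0\leq j\leq J$ as follows. For $j\leq J_1$, use regime (I), so that $s_j=\tau$. Let $\theta_j$ increase geometrically from $\theta_0$ to $\theta_{J_1}=\theta$, with ratio in $[1.05,1.1]$. For $j>J_1$, use regime (II), let $\theta_j=\theta$, and let $s_j$ be the first time at which $\chi\geq n^{0.33}(1.1)^{J_1-j}$. Let $J$ be the last index for which this threshold exceeds $\chi^*$. Thus $J=O(\log n)$. Define stopping times
\[
t_j=s_j+\frac{1+\theta_j}{\bar b\chi(s_j)},\qquad t_j'=s_j+\frac{1+1.2\,\theta_j}{\bar b\chi(s_j)}.
\]
For $j\leq J_1$ we have $t_j=\hat t+\theta_j/(b_\tau\chi(\tau))$. For $j>J_1$, Lemma \ref{lem:sub}(iii) gives $t_j-\hat t=(\theta+O(\eta))/(b\chi(s_j))$. The same holds for $t_j'$ with $1.2\,\theta_j$ in place of $\theta_j$. Hence $t_j<t_{j+1}\leq t_j'$ and $t_J<t$.

Let $\cG_j$ be the largest component of $G_n(t_j)$. Condition on $\cF_{s_j}$ and apply Lemma \ref{lem:irg} with $w=w^-(1+\theta_j)$ and $w'=w^+(1+1.2\,\theta_j)$. Its hypotheses follow from \eqref{eqn:sigma} and Lemma \ref{lem:sub}; in particular $W^2\leq\Lambda^{-10}n^{o(1)}$, while $\theta_j^3\geq\Lambda^{-9}$. By \eqref{eqn:sandwich}, the following bounds hold for all $j$ at once.
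\begin{itemize}
\item We have $|\cG_j|\geq c\theta_jn/\chi(s_j)\geq n^{0.6669}$.
\item Every component of $G_n(t_j')\setminus\cG_j$ has at most $CL_1(s_j)\theta_j^{-2}\log^3n\leq n^{0.6665}$ vertices.
\item Every path of the minimal spanning forest inside such a component has at most $CR(s_j)\theta_j^{-1}\log^2n\leq n^{0.3331}$ vertices, since it enters each blob at most once.
\end{itemize}
The first two bounds imply $\cG_j\subset\cG_{j+1}$. By the third, every vertex of $\cG_J$ is within distance $Jn^{0.3331}=o(n^{1/3})$ of $\cG_0$. Also $|\cG_J|\geq cn$, and the other components at time $t_J$ have size $n^{o(1)}$.

\emph{Step 2: the time after $t_J$.} There is a constant $K$ such that whp $b_s(i,j)\geq c$ for all $i,j>K$ and $t_J\leq s\leq t$. For $t<\infty$, choose $k,l$ with $f_\infty(k,l)>0$ and use \eqref{eqn:positive}. For $t=\infty$, use \eqref{eqn:late} with both ends of the competing edge in $\cG_J$. We stop the process if this bound fails.

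Call the component containing $\cG_J$ the giant. Define $S_p^*$ like $S_p$, but summing only over the other components of size greater than $K$. Such a component $C$ joins the giant at rate at least $c|C|$. So the giant grows at rate at least $cnS_2^*$, and $I(s)=\int_{t_J}^sS_2^*$ satisfies $\E I(t)\leq1/c$.

Mergers of two components of size at most $K$ add at most $(2K)^{10}$ to $S_{10}^*$ in total. We have $S^*_{q+1}S^*_{11-q}\leq S_2^*S_{10}^*$ for $1\leq q\leq9$. So all other mergers contribute a drift of at most
\[
CS_2^*S_{10}^*+CS_{10}^*-cS_{11}^*\leq C'S_2^*(1+S_{10}^*).
\]
Thus $e^{-C'I}(1+S_{10}^*)$ minus a bounded increasing process is a supermartingale. It follows that whp $\sup S_{10}^*\leq n^{o(1)}$. In particular, no component outside the giant ever has more than $n^{1/9}$ vertices.

The rates depend only on component sizes. Consequently,
\begin{equation}\label{eqn:uniform}
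\begin{minipage}{0.85\textwidth}
given the evolution of the partition into components, the ends of the merging edges are independent, and each is uniform in its component.
\end{minipage}
\end{equation}
Call a component absorbed by the giant a \emph{piece}. By \eqref{eqn:uniform}, each piece attaches directly to $\cG_J$ with probability at least $c$, independently of the others. Otherwise it attaches to an earlier piece. So whp every chain of pieces leading to $\cG_J$ has at most $\log^2n$ members, and every vertex of $M$ is within distance $n^{1/9}\log^2n$ of $\cG_J$. This proves the first assertion.

\emph{Step 3: the measure.} Let $E_j$ be the event that $u$ and $v$ lie in the same component of $M\setminus\cG_j$. Let $\pi_j$ be the nearest point map onto $\cG_j$. On $E_J$, the chains of $u$ and $v$ share a piece. Each step of the second chain meets the first with probability at most $Cn^{1/9-1}\log^2n$, so $\PR(E_J)\to0$.

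The law of the process after time $t_j$ is unchanged if we replace every end in $\cG_j$ of a later edge by a fresh uniform vertex of $\cG_j$. Off $E_j$, each of $u,v$ either lies in $\cG_j$ or reaches it through an edge not used by the other. Hence, given $\cF_{t_j}$ and $E_j^c$, the vertices $\pi_ju$ and $\pi_jv$ are independent and uniform in $\cG_j$.

On $E_j\setminus E_{j+1}$, the vertices $\pi_{j+1}u$ and $\pi_{j+1}v$ lie in the same component of $G_n(t_{j+1})\setminus\cG_j$. The size bounds of Step 1 needed here are $\cF_{t_{j+1}}$-measurable. When they hold, this event has conditional probability at most $n^{0.6665-0.6669}$. Summing over $j$ gives $\PR(E_0)\to0$, and the second assertion follows. \qed

\subsection{Proof of Lemma \ref{lem:core}}
Use regime (I) and condition on $\cF_\tau$. By Lemma \ref{lem:sub} and a subsequence argument, we may treat the blobs as deterministic, with
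\[
\chi\sim n^{0.33},\quad S_3\sim\beta\chi^3,\quad D_1\sim\alpha\chi^2,\quad L_1\leq\chi^2n^{o(1)},\quad R\leq\chi n^{o(1)}.
\]
Write $G^\pm=G^\pm(1+\theta_0)$, $w=w^+(1+\theta_0)$ and $H=H(w)$. In the notation of Lemma \ref{lem:irg},
\[
\theta=\sigma_2-1\sim\Lambda^{-3},\qquad\sigma_3\sim\beta\Lambda^{-5},\qquad W\leq\sigma_3n^{o(1)},\qquad\sigma_4\leq W\sigma_3.
\]
The \emph{core} of $H$ is its maximal subgraph of minimum degree at least two.

\emph{Step 1: the giant and its hanging trees.} Apply Lemma \ref{lem:irg} to the weights $(1-\theta/20)w\leq w$. The number of additional edges inside the component $\cC$ is Poisson, with mean at least $c\theta^3/\sigma_3^2\geq c\Lambda$. So, with probability $1-n^{-\omega(1)}$, one component $\cG^+$ of $H$ contains at least two cycles, and all others are \emph{small}. By this we mean that they have at most $n^{0.6665}$ vertices of $V_n$ and that their paths, drawn through the spanning trees of the blobs, have length at most $n^{0.3331}$.

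In particular, every tree component of $H$ is small with that probability. By the Mecke formula for Poisson processes, the expected number of edges $e$ such that $H-e$ has a tree component that is not small is at most $\sigma_1^2n^{-\omega(1)}=o(1)$. Hence whp all trees hanging from the core of $\cG^+$ are small.

Lemma \ref{lem:irg}, applied separately to $G^-$ and to $G^+$, gives their giants the same asymptotic weight. With \eqref{eqn:sandwich}, this shows that whp
\begin{equation}\label{eqn:samesize}
\cG_0\subset\cG^+,\qquad|\cG_0|\sim|\cG^+|\asymp n^{0.667}.
\end{equation}

\emph{Step 2: counting the core.} The number $N$ of half-edges of $H$ is twice a Poisson$(\sigma_1^2/2)$ variable. Given $N$, the half-edges have independent locations and are paired uniformly. In this step we may take $N$ to be Poisson$(\sigma_1^2)$ instead. Indeed, $\sigma_1\geq1/\sigma_3\to\infty$, and by Stirling's formula the two laws have a bounded ratio on even values with $|N-\sigma_1^2|\leq C\sigma_1$. So statements that hold whp carry over.

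We find the core by the peeling method of Janson and Luczak \cite{JL}. Give the half-edges independent uniform labels in $(0,\sigma_1)$. The numbers of labels below $y$ at the different blobs are then independent Poisson$(w_By)$ variables. Call a half-edge \emph{light} if it is the only one remaining at its blob. Repeatedly select a light half-edge, remove it, pair it with the remaining half-edge of largest label, and remove that one too. When no light half-edge is left to select, the remaining half-edges are those of the core, and their pairing is uniform.

Run $y$ downwards through the labels. A blob with at least two labels below $y$ retains exactly those half-edges. Let $Y(y)$ be the number of labels below $y$ at blobs having at least three of them. Let $Q(y)$ be the number of light half-edges other than the selected one. Then $Q$ drops by $2$ at rate $Q/y$ and by $1$ at rate $Y/y$, and the procedure ends when $Q=-1$. Until then,
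\[
\frac{Q(y)}{y^2}=\frac{Q(\sigma_1)}{\sigma_1^2}-\int_y^{\sigma_1}\frac{Y(z)}{z^3}\,dz+\mathcal{N}(y),
\]
where $\mathcal{N}$ is a martingale with predictable variation $\int_y^{\sigma_1}(4Q+Y)z^{-5}dz$. Put
\[
\psi(y)=1-\frac1y\sum_Bw_B(1-e^{-w_By}).
\]
Direct computation gives $\E Q(\sigma_1)=\sigma_1^2\psi(\sigma_1)-1$ and $\E Y(y)=y^3\psi'(y)$. Moreover,
\[
\operatorname{Var}Q(\sigma_1)\leq\sigma_1^2,\qquad\E Y(y)\leq\sigma_3y^3/2,\qquad\operatorname{Var}Y(y)\leq3\sigma_3y^3/2 .
\]

Stop also if $Q(y)>\sigma_3y^3$. These bounds and Doob's inequality show that, uniformly for $y\geq\theta/\sigma_3$ until we stop,
\[
Q(y)/y^2=\psi(y)+O_P(\sigma_3\theta^{-1/2})=\psi(y)+o_P(\theta).
\]
Since $\psi(y)\leq-\theta+\sigma_3y/2$, whp the additional stopping does not occur. The function $\psi$ is increasing and equals $-\theta+\sigma_3y/2+O(\sigma_4y^2)$. So the peeling ends at a level $(1+o_P(1))\bar y$, where $\bar y=2\theta/\sigma_3$.

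For $y\asymp\bar y$, count the sets of half-edges that lie at a common blob and have all labels below $y$. The expected number of quadruples is $y^4\sigma_4/24=o(1)$. The expected number of pairs at blobs of size at most $K$ is $O(y^2K/\chi)=o(1)$. Hence whp the core consists of blobs larger than $K$, of core degree two or three. Call the first kind \emph{items}, and let $k$ be the number of the second kind. The \emph{length} of an item is $|P_{uv}|\leq R$, where $u,v$ are the locations of its two core half-edges.

The number of triples, and the sums over pairs of $1$, $w_B$ and $|P_{uv}|$, are monotone in $y$. Each is a sum over independent blobs. Its variance is at most $C$ times its mean times the largest possible summand, because $Wy\to0$. Chebyshev's inequality shows that, up to factors $1+o_P(1)$,
\begin{equation}\label{eqn:stats}
\begin{aligned}
k&=\bar y^3\sigma_3/6=4\Lambda/(3\beta^2),&\qquad\text{number of items}&=\bar y^2/2\asymp\Lambda^4,\\
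\text{total weight of items}&=\bar y^2\sigma_3/2,&\text{total length of items}&=\bar y^2D_1/(2\chi).
\end{aligned}
\end{equation}
Here the pairs at blobs of degree three are negligible, since there are only $3k$ of them.

Given $G^+$, each edge between blobs larger than $K$ is absent from $G^-$ with probability $O(\Lambda^{-9})$. So whp all $O(\Lambda^4)$ core edges belong to $G^-$, and hence to $G_n(t_0)$. By \eqref{eqn:samesize}, $\cG_0$ is too large to lie in a hanging tree. It therefore contains the whole core of $\cG^+$, and $M_n(t_0)$ is a subtree of the MST of $\cG^+$.

\emph{Step 3: the kernel.} Condition on the half-edges of the core. A given item lies on an isolated cycle of the core with probability $1/(3k+1)$. So \eqref{eqn:stats} remains true when those items are discarded. Condition on the set of the $m$ remaining items.

The $k$ blobs of degree three then form a $3$-regular configuration model, and the items are arranged uniformly along its edges. This kernel is connected whp. It then lies in $\cG^+$, because $\cG^+$ contains two cycles.

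A uniform arrangement is produced by giving the kernel edges Dirichlet$(1,\dots,1)$ lengths and placing the items at independent uniform points. Indeed, this construction gives every arrangement the same probability. We may therefore couple the core with $\Gamma_k$ in this way.

Orient the kernel edges, and associate with each item the core edge that follows it. The core edges have independent uniform arrival times. Rank the items by the times of their edges, latest first, and call the first $r=\lfloor\Lambda^{5/2}\rfloor$ of them \emph{top items}. The ranking is uniform and independent of the arrangement. Use the positions of the top items as $Z_1,\dots,Z_r$, and add further independent points to define $\cK$. Put $k_n=k$. On the exceptional events, define these objects independently, with the correct law.

Only $3k/2$ core edges are not associated with an item. With probability $1-O(kr/m)$, none of them is among the $r$ latest. With probability $1-O(k^2/r)$, every kernel edge carries a top item. Both probabilities tend to one.

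The MST is obtained by examining the edges from latest to earliest and deleting those that lie on a cycle. The edges inside blobs are earlier than all edges of $H$. So whp the MST of $\cG^+$ cuts the core exactly next to those items at which $\cK$ is cut.

\emph{Step 4: distances.} Let $\Phi$ send each vertex of $\cG^+$ to the position in $\cK$ of the core blob that contains it or from which it hangs. At a cut, take the side to which that blob remains attached.

Let $\ell$ be the total length of the items that are not top items. Their positions are independent of $\cK$. Apply Hoeffding's inequality on a grid of mesh $1/m$. Whp, for every subinterval $S$ of an edge of $\Gamma_k$, the total length of these items in $S$ is
\[
\ell\,|S|+O(R\sqrt m\log n).
\]
A path in $\cK$ consists of at most $3k$ such intervals. The top items and the blobs of degree three contribute $O((r+k)R)$ to a path, and the hanging trees contribute $O(n^{0.3331})$. Since $k\sqrt m\asymp\Lambda^3$, the total error is $o(n^{1/3})$.

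This proves the distortion bound in (ii), with
\[
a_n=\frac{\ell}{2(3k/4)^{2/3}n^{1/3}}=(1+o_P(1))\frac{D_1}{\chi\sigma_3^{2/3}n^{1/3}}=(1+o_P(1))\frac{D_1}{S_3^{2/3}},
\]
where we used \eqref{eqn:stats} and \eqref{eqn:sigma}. The estimate for intervals also shows that the image of $\Phi$ is $o_P(1)$-dense. So (i) and (ii) hold.

\emph{Step 5: the measure.} By \eqref{eqn:samesize}, we may take $u,v$ to be uniform in $\cG^+$. The core blobs contain $O(\Lambda^4L_1)=o(|\cG^+|)$ vertices, and each hanging tree contains $o(|\cG^+|)$ vertices. So whp $u$ and $v$ lie in different hanging trees.

Given the core and the hanging trees themselves, the trees are attached to independent blobs of the core of $\cG^+$, chosen with probabilities proportional to $w_B$. This is because the edge intensities of $H$ have product form. These probabilities do not depend on the arrangement or the ranking. By \eqref{eqn:stats}, each is at most $n^{o(1)}/m$.

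Since $k+r=O(\Lambda^{5/2})$, whp $u$ and $v$ hang from two different items, neither of which is a top item. The positions of two such items are independent, uniform, and independent of $\cK$. This proves (iii). \qed

\subsection{Proof of Lemma \ref{lem:cont}}
Let $e=3k/2$. Choose two independent uniform points of $\Gamma_k$ and join them by a new edge. Let this edge carry an independent Beta$(2,e+2)$ fraction of the new total length, and mark a uniform point on it. We claim that, after normalizing lengths, the result is within total variation distance $O(1/k)$ of $(\Gamma_{k+2},Z_1)$.

With probability $1-O(1/k)$, the two points lie on different edges. Given this, the two edges are uniform, and the $e+2$ old segments have Dirichlet$(1,\dots,1)$ proportions. In $\Gamma_{k+2}$, the edge containing $Z_1$ is uniform, its length is Beta$(2,e+2)$, and the other proportions are Dirichlet$(1,\dots,1)$. With probability $1-O(1/k)$, this edge is not a loop and none of the four adjacent half-edges are paired with each other. Given this, deleting the edge and suppressing its ends gives a configuration model with two uniform distinct marked edges. The claim follows.

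If $\Gamma_k$ is connected, the new edge is cut at its marked point. The later cutting points that fall in $\Gamma_k$ are independent and uniform there. So the new tree is the old tree with two segments attached at independent uniform points.

Repeat this operation $(k'-k)/2=o(k)$ times. The accumulated error in total variation is $o(1)$. Measure lengths so that $\Gamma_k$ has length one. The total added length is then $o_P(1)$, and whp each added edge has length $O(\log^2k/k)$. Each new segment attaches to the original tree with probability at least $1/2$, so whp every chain of segments has $O(\log k)$ members.

The two trees are therefore at Hausdorff distance $O(\log^3k/k)=o(k^{-2/3})$, and their normalized length measures differ by $o_P(1)$ in total variation. The two normalizing factors for distances have ratio $1+o_P(1)$. This proves the lemma. \qed

\subsection{Some examples}\label{sec:examples}
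A bounded size rule with cutoff $K$ is stable with $A=K+1$. It has $f(i,j;k,l)=1/2$ when all four sizes exceed $K$. So it is permissive and satisfies \eqref{eqn:late}, which proves Corollary \ref{cor:bsr}. The Bohman--Frieze rule adds the first edge exactly when both its ends are isolated. For it, $b=1-\rho_1(t_c)^2$.

The product and sum rules are stable with $A=2$, and $f_\infty\equiv0$. They fall under Theorem \ref{thm:class}(a). The reverse rules, which select the larger product or sum, have $f_\infty\equiv1$ and $b=2$. Theorem \ref{thm:class}(b) applies to them, and Theorem \ref{thm:mst} applies for every finite $t>t_c$.

Finally, fix $p>0$ and a stable rule. At each step, add the first edge with probability $p$, and follow the rule otherwise. The resulting rule is stable and has $f\geq p/2$ everywhere. So Theorem \ref{thm:class}(b) applies, and Theorem \ref{thm:mst} holds for all $t\in(t_c,\infty]$. For the product rule perturbed in this way, $b=p$. Thus an arbitrarily small proportion of random edges returns explosive percolation to the Erd\H{o}s--R\'enyi class, with
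\[
s_2(t)\sim\frac{1}{p\,(t_c-t)}\qquad\text{and}\qquad n^{-1/3}M_n(\infty)\stackrel{d}{\longrightarrow}c_F\,\cM .
\]

\end{document}
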